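\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\setlist[enumerate]{leftmargin=3em,itemsep=.2ex,label=\textup{(\roman*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\rZ}{\mathrm Z}\newcommand{\sT}{\mathscr T}\newcommand{\sN}{\mathscr N}
\newcommand{\cY}{\mathcal Y}\newcommand{\cO}{\mathcal O}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
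\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{Ind}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\newcommand{\stage}[2]{\par\smallskip\noindent\textbf{#1.} \textit{#2}\par\smallskip}

\title[Eigenvalues and conductors]{Eigenvalues and conductors of irreducible\\ representations of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C15 (Primary), 20C33 (Secondary)}

\begin{document}

\begin{abstract}
The conductor of a character is the least $n$ such that its values lie in the $n$th cyclotomic field. We prove that in every irreducible complex representation of a finite group, some element has an eigenvalue whose order is the conductor of the character. This was conjectured by Boltje, Kleshchev, Navarro and Tiep, as a strengthening of a conjecture of Feit. The proof relies on the classification of finite simple groups, and uses Smith theory to carry eigenvalues across Deligne--Lusztig induction.
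\end{abstract}

\maketitle

\section{Introduction}

Irrational character values force a finite group to have elements of large order. The first theorems of this kind are due to Blichfeldt and Burnside, and were extended by Brauer \cite{Br}. Let $c(\chi)$ denote the \emph{conductor} of a character $\chi$, that is, the least $n$ for which the field of values $\Q(\chi)$ lies in the $n$th cyclotomic field. In 1980, Feit \cite{Fe} asked whether a finite group with an irreducible character $\chi$ must have an element of order $c(\chi)$. Amit and Chillag \cite{AC}, and independently Ferguson and Turull \cite{FT}, showed that solvable groups do. Boltje, Kleshchev, Navarro and Tiep \cite{BKNT} reduced the question to an inductive condition on simple groups, which is verified for several families in \cite{BKNT,Ta}.

The authors of \cite{BKNT} also conjectured that $c(\chi)$ is the order of a single eigenvalue in the representation affording $\chi$ (see also \cite[Conjecture~A]{BN} and \cite[Conjecture~2.4]{Hu}). They proved this for solvable groups. Boltje and Navarro \cite{BN} restated it in terms of Adams operations. They report that it holds for the sporadic simple groups, and that it has not been reduced to a condition on simple groups. We prove this stronger conjecture.

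\begin{thm}\label{thm:main}
Let $\rho$ be an irreducible complex representation of a finite group $G$, with character $\chi$. Then for some $g\in G$, the operator $\rho(g)$ has an eigenvalue of order $c(\chi)$.
\end{thm}

An element of order $n$ need not have an eigenvalue of order $n$, even in a faithful irreducible representation (see Example~\ref{exe:A8}). So the theorem is not a formal consequence of a positive answer to Feit's question. It does contain such an answer.

\begin{cor}\label{cor:main}
Let $\chi$ be an irreducible character of $G$, and set $n=c(\chi)$.
\begin{enumerate}
\item The restriction of $\chi$ to some cyclic subgroup has a linear constituent of order $n$. In particular, $G$ has an element of order $n$.
\item For a set $\pi$ of prime divisors of $n$, put $n(\pi)=\exp(G)_{\pi'}\prod_{r\in\pi}(n_r/r)$. Then
\[
\sum_{\pi}(-1)^{|\pi|}\sum_{g\in G}\chi\big(g^{n(\pi)}\big)>0 .
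\]
\end{enumerate}
\end{cor}

Part (i) restates the theorem, and (ii) is equivalent to it by \cite[Corollary~C]{BN}.

\begin{rem}
When $c(\chi)$ is a prime power the theorem is obvious; the difficulty is to serve all primes at once. Caprace, Janssens and Thilmany \cite{CJT} met the same difficulty for center-preserving representations, and our criterion in Section~\ref{sec:witness} echoes their approach. They attach to each prime a minimal normal subgroup that witnesses the required property. They show that either one can pass to a smaller situation, or the witnesses are independent. In the latter case a single irreducible representation is non-trivial on all of them, and Frobenius reciprocity concludes. Here the witnesses are minimal subgroups of $\Gal(\Q(\chi)/\Q)$, one for each prime divisor of $c(\chi)$. The bulk of the work is the corresponding alternative, Theorem~\ref{thm:tech}.
\end{rem}

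\noindent\textbf{Notation.}
For a set of primes $\pi$ with complement $\pi'$, the $\pi$-part of an integer or of an element $x$ of finite order is written $x_\pi$. The group of linear characters of $G$ is $\Lin(G)$. The \emph{center} $\rZ(\chi)$ of $\chi\in\Irr(G)$ consists of the elements acting as scalars. By the eigenvalues of $g$ in $\chi$ we mean those in a representation affording $\chi$. We use Clifford theory as in \cite[Chapters 6 and 11]{Is}.

We identify $\Gal(\Q^{\mathrm{ab}}/\Q)$ with $\prod_r\Z_r^\times$, and write $\sigma_r$ for the component of $\sigma$ in the factor $\Z_r^\times$, which moves only roots of unity of order divisible by $r$. The letter $\ell$ denotes an odd prime. For $r\neq\ell$, let $\sT_r$ be the Sylow $\ell$-subgroup of $\Z_r^\times$, and set
\[
\sT=\prod_{r\ne\ell}\sT_r .
\]
Thus $\sT$ fixes the roots of unity of $\ell$-power order. The group $\sT_r$ acts faithfully on the $r$th roots of unity, and is trivial unless $r\equiv1 \pmod \ell$, which forces $r\ge7$. The stabilizer of $\chi$ in $\sT$ is $\sT_\chi$.

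\medskip
\noindent\textbf{Outline.}
Section~\ref{sec:witness} treats characters whose witnesses are independent. Section~\ref{sec:descent} introduces descents, which allow one to pass to a proper subgroup, and rigid characters, whose witnesses stay independent. Section~\ref{sec:lie} shows that a group of Lie type always provides one or the other. The proof is assembled in Section~\ref{sec:proof}, which ends with examples.

\section{Characters with independent witnesses}\label{sec:witness}

Let $\chi\in\Irr(G)$, $n=c(\chi)$ and $\Gamma=\Gal(\Q(\chi)/\Q)$. For each prime $r\mid n$, the minimality of $n$ provides $\tau_r\in\Z_r^\times$ with $\tau_r\equiv1\pmod{n_r/r}$, whose image in $\Gamma$ generates a subgroup $M_r$ of prime order. We call $M_r$ a \emph{witness} for $r$.

\begin{prop}\label{prop:witness}
Suppose that for some prime $t$, the group $\Gamma$ has a linear character that is non-trivial on every $M_r$ of order different from $t$. Then the conclusion of Theorem~\ref{thm:main} holds for $\chi$.
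\end{prop}

\begin{proof}
The $t'$-part of this character gives a ring homomorphism $f\colon\Z[\Gamma]\to\bar\F_t$. For every $r$, it kills the sum of the elements of $M_r$, hence every $M_r$-invariant element of $\Z[\Gamma]$. For a virtual character $\eta$ of $G$, set
\[
f(\eta)=f\Big(\sum_{\gamma\in\Gamma}\langle\eta,\chi^\gamma\rangle\gamma\Big).
\]
Then $f(\chi)=1$, whereas $f(\eta)=0$ if some $\tau_r$ fixes $\eta$. By Brauer's induction theorem, there is a linear character $\varphi$ of a subgroup $K$ with $f(\ind_K^G\varphi)\neq0$. No $\tau_r$ fixes $\varphi$, so $n$ divides the order of $\varphi$. By Frobenius reciprocity, $\varphi$ occurs in the restriction of some $\chi^\gamma$. Hence some element of $K$ has an eigenvalue of order $n$ in $\chi^\gamma$, and therefore in $\chi$.
\end{proof}

\begin{defn}
A character $\chi$ is \emph{$\ell$-split} if $\sigma\in\sT_\chi$ implies $\sigma_r\in\sT_\chi$ for all $r$.
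\end{defn}

For example, linear characters are $\ell$-split.

\begin{cor}\label{cor:split}
If $\chi\in\Irr(G)$ is $\ell$-split for every odd prime $\ell$, then the conclusion of Theorem~\ref{thm:main} holds for $\chi$.
\end{cor}

\begin{proof}
Fix $\ell$. A witness $M_r$ of order $\ell$ with $r\ne\ell$ lies in the image of $\sT_r$. These witnesses therefore generate their direct product $P$, which has a character that is non-trivial on each factor. If $M_\ell\le P$, then $M_\ell$ projects non-trivially to some factor. That factor has $\ell-1\ge2$ non-trivial characters, so we can make our character non-trivial on $M_\ell$ as well. If $M_\ell$ has order $\ell$ and is not contained in $P$, we extend the character non-trivially to $P\times M_\ell$. In all cases, $\Gamma$ has a character of $\ell$-power order that is non-trivial on every witness of order $\ell$. Take the product over all odd $\ell$, and apply Proposition~\ref{prop:witness} with $t=2$.
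\end{proof}

\section{Descents and rigid characters}\label{sec:descent}

Conditions (D1) and (D2) below are a weak relative of the inductive Feit condition of \cite{BKNT}. Condition (D3) keeps track of eigenvalues.

\begin{defn}
A \emph{descent} of $\chi\in\Irr(G)$ consists of a proper subgroup $H<G$ and a character $\psi\in\Irr(H)$ with the following properties.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item $\rZ(\chi)\le H$, and each element of $\rZ(\chi)$ acts by the same scalar in $\psi$ as in $\chi$.
\item If $\sigma\in\Gal(\Q^{\mathrm{ab}}/\Q)$ and $\mu\in\Lin(G)$ satisfy $\psi^\sigma=\psi\mu|_H$, then $\chi^\sigma=\chi\mu$.
\item If $a$ is an eigenvalue of $g\in H$ in $\psi$ and $c$ is a root of unity, then $g$ has an eigenvalue $a'$ in $\chi$ such that the order of $ca$ divides that of $ca'$.
\end{enumerate}
\end{defn}

Thanks to the factor $c$, condition (D3) survives when $\chi$ and $\psi$ are both multiplied by a character of $G$.

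\begin{lem}\label{lem:descent}
Let $\chi\in\Irr(G)$.
\begin{enumerate}
\item If $\chi$ is imprimitive, then it has a descent.
\item An inflation of $\chi$ has a descent if and only if $\chi$ has one.
\item Suppose that $\chi=\wh\theta\beta$, where $\wh\theta\in\Irr(G)$ restricts irreducibly to $N\trianglelefteq G$ and $\beta\in\Irr(G)$ is trivial on $N$. If $\beta$ has a descent, then so does $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), any character of a proper subgroup that induces $\chi$ is a descent. In (ii), let $K$ be the kernel of the surjection onto $G$. By (D1), a descent $(H,\psi)$ of the inflation has $K\le\ker\psi$. Hence any $\mu$ as in (D2) is trivial on $K$, and the descents of the two characters correspond.

For (iii), let $(H,\psi)$ be a descent of $\beta$. Then $N\le\ker\psi$, so $\wh\theta|_H\psi$ is irreducible by Gallagher's theorem. It satisfies (D3), and also (D1) because $\rZ(\chi)=\rZ(\wh\theta)\cap\rZ(\beta)$. Suppose that $(\wh\theta\psi)^\sigma=\wh\theta\psi\mu$ on $H$. Restricting to $N$ shows that $\wh\theta^\sigma=\wh\theta\mu\nu$ for some $\nu\in\Lin(G/N)$. By Gallagher's theorem $\psi^\sigma=\psi\nu^{-1}$. Hence $\beta^\sigma=\beta\nu^{-1}$ and $\chi^\sigma=\chi\mu$.
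\end{proof}

\begin{lem}\label{lem:twist}
Let $\theta\in\Irr(N)$ be afforded by $\rho$. For each $\sigma\in\sT_\theta$, there is a unique linear character $\omega_\sigma$ of $\Aut(N)_\theta$ of $\ell$-power order such that
\begin{equation}\label{eq:twist}
\tr(\rho(x)A)^\sigma=\omega_\sigma(a)\tr(\rho(x)A)\qquad(x\in N)
\end{equation}
whenever $a\in\Aut(N)_\theta$ and the operator $A$ have $\ell$-power order and $A\rho(\cdot)A^{-1}=\rho\circ a$. Moreover $\omega_{\sigma\tau}=\omega_\sigma\omega_\tau$.

If $N\trianglelefteq G$ and $\theta$ is $G$-invariant, then $G$ has a finite central extension $\wh G$, to which $N$ lifts as a normal subgroup, such that $\theta$ has an extension $\wh\theta\in\Irr(\wh G)$ with $\wh\theta^\sigma=\wh\theta\omega_\sigma$ for all $\sigma\in\sT_\theta$.
\end{lem}

\begin{proof}
Choose a central extension $\wh G$ to which $\theta$ extends, and an extension $\wh\theta$. Then $\wh\theta^\sigma=\wh\theta\mu_\sigma$ for a $1$-cocycle $\sigma\mapsto\mu_\sigma\in\Lin(\wh G/N)$. As $\sT_\theta$ acts through an $\ell$-group, the $\ell'$-part of this cocycle is a coboundary. After changing $\wh\theta$, every $\mu_\sigma$ thus has $\ell$-power order, and $\sigma\mapsto\mu_\sigma$ is a homomorphism.

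If $A$ is the operator of an $\ell$-element $g\in\wh G$, then \eqref{eq:twist} holds with $\mu_\sigma(g)$ in place of $\omega_\sigma(a)$. The automorphism $a$ determines $A$ up to a root of unity of $\ell$-power order, and the traces in \eqref{eq:twist} are not all zero. So $\mu_\sigma(g)$ depends only on $a$. The case $G=N\rtimes\Aut(N)_\theta$ now defines $\omega_\sigma$, and in general $\mu_\sigma$ is its pull-back.
\end{proof}

\begin{defn}
Let $N\trianglelefteq G$. A $G$-invariant character $\theta\in\Irr(N)$ is \emph{$\ell$-rigid in $G$} if it is $\ell$-split and $\omega_\sigma$ is trivial on $G$ for every $\sigma\in\sT_\theta$.
\end{defn}

\section{Groups of Lie type}\label{sec:lie}

This section is devoted to the following statement.

\begin{prop}\label{prop:lie}
Let $X_1$ be a quasisimple group, equal to the group of fixed points of a Steinberg endomorphism of a simply connected simple algebraic group $\bS$. Suppose that $X=X_1^k$ is normal in $G$, and that $G$ permutes its $k$ factors transitively. Let $\chi\in\Irr(G)$ restrict to a multiple of a non-trivial character $\theta\in\Irr(X)$. If $\chi$ has no descent, then $\theta$ is $\ell$-rigid in $G$.
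\end{prop}

We keep these hypotheses throughout the section; in particular, \emph{$\chi$ has no descent}. Let $p$ be the characteristic and $l$ the rank of $\bS$, and write $\theta=\theta_1\otimes\dots\otimes\theta_k$. The \emph{type} is that of $\bS$.

\subsection{The setting}\label{subsec:setting}
Following Digne \cite{Di}, we make all automorphisms algebraic by restriction of scalars. Write $X_1=\bS^{\gamma F_0^m}$. Here $\gamma$ is a graph automorphism and $F_0$ is the standard Frobenius map over $\F_p$, or its square root in types $B_2$, $F_4$ with $p=2$ and $G_2$ with $p=3$. On $\bS^m$, put $\tau(x_1,\dots,x_m)=(\gamma x_m,x_1,\dots,x_{m-1})$ and $F=\tau F_0$. Then $(\bS^m)^F\cong X_1$, and $F_0$ acts on this group as $\tau^{-1}$. Set $\bG=(\bS^m)^k$, so that $X=\bG^F$. By Steinberg's description of $\Aut(X_1)$ (see \cite[\S2.5]{GLS}), every automorphism of $X$ extends uniquely to an algebraic automorphism of $\bG$ commuting with $F$. Thus $G$ acts on $\bG$. By a \emph{factor} of $\bG$ we mean one of the $mk$ copies of $\bS$.

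Take a regular embedding $\bG\le\wt\bG$, built factor by factor, with $\wt\bG=\GL_{l+1}^{mk}$ in type $A$. Let $\wt X=\wt\bG^F=\wt X_1^k$, and let $\wt\theta=\wt\theta_1\otimes\dots\otimes\wt\theta_k\in\Irr(\wt X)$ lie over $\theta$. Its restriction to $X$ is multiplicity-free. In types $B$, $C$ and $D$, we choose $\wt\theta$ with central character of $2$-power order. Let $(\wt\bT,\wt\lambda)$ be an $F$-stable maximal torus and a character of $\wt\bT^F$ whose geometric Lusztig series contains $\wt\theta$. Let $(\bT,\lambda)$ be its restriction to $\bG$.

Write $W$ for the Weyl group and $Y$ for the cocharacter lattice of $\bT$. Using $\bT^F\cong Y/(F-1)Y$, we view $\lambda$ as an $F$-invariant character of $Y$ of order prime to $p$, and similarly for $\wt\lambda$. Geometric conjugacy is then conjugacy of these characters under $\bG$ \cite[\S5]{DL}. For a set of primes $\pi$, put
\[
\Phi_\pi=\{\text{roots }\alpha\mid\lambda_\pi(\alpha^\vee)=1\},
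\]
and let $W_\pi$ be the reflection group of $\Phi_\pi$. When $\pi$ consists of all primes, we write $\Phi_\lambda$ and $W^\circ_\lambda$.

A cocharacter $v\in Y$ defines a parabolic subgroup $\bL\bU$, where $\bL=C_\bG(v)$. If $\bL$ is $F$-stable, set
\[
\cY=\{z\in\bG\mid z^{-1}F(z)\in\bU\}.
\]
Suppose that $H\le G$ normalizes $\bL$ and $\bU$ and contains $\bL^F$. Then the group of pairs $(g,h)\in XH\times H$ with $gh^{-1}\in X$ acts on $\cY$ by $z\mapsto (gh^{-1})\cdot{}^hz$. The Lefschetz numbers $\mathscr L(g,h)$ of this action are integers \cite[3.3]{DL}. We use the following known results, for which \cite{DM,GM} are general references.

\begin{enumerate}[label=\textup{(L\arabic*)}]
\item If $\xi\in\Irr(\bL^F)$ is in the geometric series of some pair, then so are the constituents of each $\mathrm H^i_c(\cY)\otimes_{\bL^F}\xi$ \cite[Theorem~11.4]{BR}.
\item If the stabilizer of $\lambda$ in $W$ lies in the Weyl group of $\bL$, then $\pm R_\bL^\bG$ is a bijection between the geometric series of $(\bT,\lambda)$ in $\bL^F$ and in $X$ (Lusztig; see \cite[13.25]{DM}).
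\item Let $t\ne p$ be a prime such that $\Phi_{t'}$ consists of roots of $\bL$. Let $\cO$ be the ring of integers of a large finite extension of $\Q_t$, and let $N$ be an $\cO[\bL^F]$-lattice affording a character in the series of $(\bT,\lambda)$. Then $\mathrm R\Gamma_c(\cY,\cO)\otimes^{\mathrm L}_{\cO[\bL^F]}N$ has torsion-free cohomology, concentrated in a single degree $d$ that depends only on $\cY$ (Bonnaf\'e--Rouquier \cite[Theorem~11.7]{BR}; see also \cite[\S7]{BDR}). Taking $t\nmid|X|$, concentration holds in characteristic zero whenever $\Phi_\lambda$ consists of roots of $\bL$.
\item Jordan decomposition \cite[4.23]{Lu} attaches to $\wt\theta$ a unipotent character $\upsilon$ of a reductive group with Weyl group $W^\circ_\lambda$. Up to sign, $\wt\theta$ and $\upsilon$ have the same multiplicities in corresponding Deligne--Lusztig characters. These multiplicities determine the unipotent characters in types $A$, $B$, $C$, $D$ (including ${}^3D_4$, excluding ${}^2B_2$), and in types $E_6$, ${}^2E_6$ apart from one complex conjugate pair of cuspidal characters (see \cite[\S4.5]{GM}).
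\end{enumerate}

In type $A$ we need more precise data \cite{LS}. Write $X_1=\SL_{l+1}(\varepsilon q)$ with $\varepsilon=\pm1$, and let $\mu$ be the group of $(q-\varepsilon)$th roots of unity. The action of $G$ extends to $\wt\bG$. The system $\Phi_\lambda$ belongs to a Levi subgroup $\wt\bM$, the character $\wt\lambda$ extends to $\wt\bM^F$, and $\wt\theta=\pm R_{\wt\bM}^{\wt\bG}(\zeta)$ with $\zeta=\wt\lambda\upsilon$. The pair $(\wt\bM,\zeta)$ is unique up to $X$-conjugacy. Each block of $\wt\bM$ carries a partition, given by $\upsilon$, and a root of unity, namely the value of $\wt\lambda$ on the standard cocharacters $e_i$ of that block. The blocks of the first factor thus define a finitely supported function $\Lambda$ from roots of unity to partitions, and $\Lambda$ determines $\wt\theta_1$. A Galois automorphism $\sigma$ replaces $\Lambda$ by $\Lambda\circ\sigma^{-1}$, and $\Lin(\wt X_1/X_1)\cong\mu$ acts by translations. Put
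\[
H_0=\{g\in N_G(\wt\bM)\mid {}^g\zeta\in\zeta\Lin(\wt X/X)\}.
\]
Since $G$ fixes $\theta$, we have $G=XH_0$.

Next we define a group $\sN$ of automorphisms of $\bG$ that normalize $\bT$ and fix $\lambda$. Outside type $A$, it consists of all such automorphisms of the form $\ad(y)g$ with $y\in\bG$ and $g\in G$. In type $A$, it consists of those with $y\in\wt\bM\cap\bG$ and $g\in H_0$. Let $B$ be the finite group induced by $\sN$ on $Y$. It contains $W^\circ_\lambda$ and is normalized by $F$. Set
\[
V=(Y\otimes\Q)^B,\qquad V_\pi=\{v\in V\mid W_\pi\text{ fixes }v\},\qquad\delta_\pi=|\det(F-1\mid V_\pi)|.
\]
If $\pi\subseteq\pi_1$, then $V_\pi\subseteq V_{\pi_1}$ and $\delta_\pi$ divides $\delta_{\pi_1}$.

The groups $B$ and $G$ have the same orbits on the factors of $\bG$, and $F$ permutes these orbits cyclically. Let $m_0$ be their number, a divisor of $m$. Let $V^0_\pi\subseteq V^0$ be the parts of $V_\pi\subseteq V$ supported on the orbit of the first factor, and let $Y_1$ be the cocharacter lattice of that factor. Projection identifies $V^0$ with the vectors of $Y_1\otimes\Q$ fixed by the stabilizer of that factor in $B$. Moreover $\delta_\pi=|\det(F^{m_0}-1\mid V_\pi^0)|$.

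\begin{lem}\label{lem:lattice}
Outside type $A$, let $r\ge7$ be a prime dividing the order of $\lambda$. Then $\lambda_r$ factors through the image of $Y$ under the $BW_r$-invariant projection to $V_r$. In particular $V_r\neq0$.
\end{lem}

\begin{proof}
As $\lambda_r$ factors through the coinvariants of $BW_r$ on $Y$, it suffices to show that these have no $r$-torsion. They are a direct sum of groups of coinvariants of one factor under its stabilizer. The prime $r$ is good and does not divide the order of the fundamental group. So $W_r$ is a parabolic subgroup of $W$, and is the full stabilizer of $\lambda_r$ in $W$. The coinvariants of $W_r$ on a factor therefore have only $2$-torsion, and the stabilizer of the factor acts on them through a group of diagram automorphisms. The order of this group divides $6$, and the lemma follows.
\end{proof}

\subsection{Constructing descents}
The next lemma is a character-level version of the equivariant Bonnaf\'e--Rouquier correspondence; compare \cite{Ru}.

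\begin{lem}\label{lem:levi}
Let $0\ne v\in V\cap Y$ be such that $\bL=C_\bG(v)$ is $F$-stable. Let $H$ consist of the elements of $G$ that act on $\bG$ as members of $\ad(\bL)\sN$. After inflating $\chi$ to a central extension of $G$, there is $\wh\xi\in\Irr(H)$ lying over a character in the series of $(\bT,\lambda)$ such that
\[
\wh\theta=\mathrm H^d_c(\cY)\otimes_{\bL^F}\wh\xi
\]
extends $\theta$. The pair $(\wh\theta,\wh\xi)$ satisfies \textup{(D1)}, but not \textup{(D3)}.
\end{lem}

\begin{proof}
The group $H$ normalizes $\bL$ and $\bU$, so $H\cap X=\bL^F\neq X$. We first show that $G=XH$, and that $\theta=\mathrm H^d_c(\cY)\otimes\xi$ for an $H$-invariant $\xi\in\Irr(\bL^F)$ in the series of $(\bT,\lambda)$.

Assume that the type is not $A$, and let $g\in G$. As $g$ fixes $\theta$, we have $\ad(y)g\in\sN$ for some $y\in\bG$. Then also $\ad(F(y))g\in\sN$, so $F(y)y^{-1}$ fixes $v$ and lies in $\bL$. By Lang's theorem $\bL y$ meets $X$, whence $g\in XH$. By (L2) and (L3), the series of $(\bT,\lambda)$ in $\bL^F$ contains a unique $\xi$ that is sent to $\theta$. Since $H$ preserves this series, it fixes $\xi$.

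In type $A$ we have $H_0\le H$, so $G=XH$ and $H=\bL^FH_0$. Let $\wt\bL=C_{\wt\bG}(v)$. The irreducible character $\wt\xi=\pm R_{\wt\bM}^{\wt\bL}(\zeta)$ is sent to $\wt\theta$. If $z\in\Lin(\wt X/X)$ fixes $\wt\theta$, then $\zeta z$ is conjugate to $\zeta$ under $H_0\cap X\le\bL^F$, so $z$ fixes $\wt\xi$. The converse is clear. Hence the multiplicity-free restrictions $\wt\xi|_{\bL^F}$ and $\wt\theta|_X$ have the same number of constituents. By (L3), the constituents of the former are sent to conjugate characters whose sum is the latter. So exactly one of them, say $\xi$, is sent to $\theta$. As $H_0$ fixes $\wt\xi|_{\bL^F}$ and $\theta$, it fixes $\xi$.

After pulling back along a Schur cover of $G/X$, we may extend $\xi$ to $\wh\xi\in\Irr(H)$. Then $\wh\theta$ extends $\theta$. Hence $\chi=\wh\theta\beta$ with $\beta\in\Irr(G/X)$, and $\chi=\mathrm H^d_c(\cY)\otimes\psi$ for $\psi=\wh\xi\beta$. An element $z$ of $\rZ(\chi)$ or $\rZ(\wh\theta)$ centralizes $X$ modulo its center, hence centralizes the perfect group $X$. So $(z,z)$ acts trivially on $\cY$, which gives (D1) for both pairs. Next, $\chi$ is computed from $\psi$ by means of the integers $\mathscr L(g,h)$. This operation commutes with Galois conjugation and with multiplication by $\Lin(G)=\Lin(G/X)$, which gives (D2). If $(\wh\theta,\wh\xi)$ satisfied (D3), then so would $(\chi,\psi)$, and $\chi$ would have a descent.
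\end{proof}

The next two lemmas exclude situations in which (D3) can be established. The first uses Smith theory in the form of Tate cohomology, in the manner of Treumann and Venkatesh \cite{TV}.

\begin{lem}\label{lem:smith}
\begin{enumerate}
\item No non-zero $v\in V$ satisfies $Fv=pv$.
\item Let $t$ be an odd prime, with $t\geq7$ outside type $A$. Then $t\nmid\delta_{t'}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $Fv=pv$, then $\bL$ and $\bU$ are $F$-stable, and the cohomology of $\cY$ is the permutation module on $X/\bU^F$. The subset $\bL^F\bU^F/\bU^F$ shows that $\wh\xi$ is a constituent of $\wh\theta|_H$. So (D3) holds, contrary to Lemma~\ref{lem:levi}. This proves (i).

Suppose that $t\mid\delta_{t'}$. Then $t\ne p$, and the torus of the adjoint group corresponding to $V_{t'}$ has an $F$-fixed element $x$ of order $t$. View $x$ as an automorphism of $\bG$. Its fixed points form a proper $F$-stable Levi subgroup $\bL$, whose root system contains $\Phi_{t'}$.

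\stage{Step 1}{We have $\bL=C_\bG(v)$ for some $v\in V\cap Y$.}

Outside type $A$, consider the center $\mathbf Z$ of the image of $\bL$ in the adjoint group. It is a torus containing $x$. As in Lemma~\ref{lem:lattice}, the stabilizer in $B$ of a factor acts on the corresponding factor of $\mathbf Z$ through a group of order dividing $6$. Hence $x$ lies in the torus $(\mathbf Z^B)^\circ$, and a generic cocharacter of that torus will do.

In type $A$, lift $x$ to a $B$-fixed element of $\wt\bT$, with diagonal entries $x_i$. Choose $f\colon\bar\F_p^\times\to\Q$ with $f(a^{-1})=-f(a)$, injective except that $f(\pm1)=0$. Since $B$ permutes the vectors $\pm e_i$, it fixes $\sum f(x_i)e_i$. Two entries in the same factor have a ratio of odd order, so this vector is orthogonal to exactly the roots of $\bL$. A multiple of its projection to $Y\otimes\Q$ will do.

\smallskip
Apply Lemma~\ref{lem:levi} to $v$, and let $N$ be an $\cO[H]$-lattice affording $\wh\xi$.

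\stage{Step 2}{The $\cO[H]$-module $N/tN$ is a subquotient of a lattice $M$ affording $\wh\theta|_H$.}

The automorphism $x$ acts on $\cY$. It commutes with the action of $H$ by automorphisms, and with right multiplication by $\bL^F$. For a locally closed subset $\mathcal Z$ of $\cY$ stable under these three actions, put
\[
C(\mathcal Z)=\mathrm R\Gamma_c(\mathcal Z,\cO)\otimes^{\mathrm L}_{\cO[\bL^F]}N,
\]
a complex of modules for $H\times\langle x\rangle$. By (L3), $C(\cY)$ is a shift of a lattice $M$ affording $\wh\theta|_H$.

Let $\cY_1=\{z\in\cY\mid{}^xz\in z\bL^F\}$. The group $\bL^F\times\langle x\rangle$ acts freely on $\cY\setminus\cY_1$. By \cite[3.5]{DL}, the complex $C(\cY\setminus\cY_1)$ is therefore perfect over $\cO[\langle x\rangle]$, and its Tate cohomology for $\langle x\rangle$ vanishes. Hence
\[
\wh{\mathrm H}^{-d}(\langle x\rangle,M)\cong\wh{\mathrm H}^0(\langle x\rangle,C(\cY_1))
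\]
as $H$-modules. The fixed locus $\cY^x=\cY\cap\bL=\bL^F$ is open and closed in $\cY_1$, being a fiber of the map $z\mapsto z^{-1}\cdot{}^xz$ to a finite set. So $C(\cY^x)=N$, with $x$ acting trivially, is a direct summand of $C(\cY_1)$. Thus $N/tN$ is a summand of $\wh{\mathrm H}^{-d}(\langle x\rangle,M)$. The latter is a subquotient of $M$, because $\langle x\rangle$ is cyclic.

\stage{Step 3}{Condition \textup{(D3)} holds.}

Let $g,a,c$ be as in (D3), with $\cO$ large enough to contain $c$. Let $h$ be the operator $cg$ on $M$ and on $N$. Let $M_a$ and $N_a$ be the eigenspaces of $h_{t'}$ for the eigenvalue $(ca)_{t'}$. They are cut out by an idempotent, so $N_a/tN_a$ is a subquotient of $M_a$. In particular $M_a\ne0$. A power of $h_t$ that is trivial on $M_a$ is trivial on $N_a/tN_a$. It is then trivial on $N_a$, since for odd $t$ no root of unity other than $1$ is congruent to $1$ modulo $t$. Hence $h_t$ has an eigenvalue on $M_a$ of order at least that of $(ca)_t$. This is (D3), contradicting Lemma~\ref{lem:levi}.
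\end{proof}

\begin{lem}\label{lem:size}
Suppose that $X_1$ is $F_4(q)$, $E_6(q)$, ${}^2E_6(q)$, $E_7(q)$ or $E_8(q)$, and that $V\ne0$. Put $\nu=0,3,6,12$ for $l=4,6,7,8$ respectively. Put $z=1$ if $q=2$, and $z=3$ otherwise. Then
\[
\theta_1(1)<\frac{|X_1|_{p'}}{z\,q^\nu(q+1)^l}.
\]
\end{lem}

\begin{proof}
Suppose not. Let $h$ be an operator of finite order. Given numbers $c_t$ for some primes $t$ such that $h_t$ is not a scalar, call an eigenvector of $h$ \emph{admissible} if its eigenvalue $a$ satisfies $a_t\neq c_t$ for all these $t$.

\stage{Step 1}{If $h$ implements an automorphism of $X_1$ in the representation $\theta_1$, then it has two independent admissible eigenvectors.}

Replace each $h_t$ and $c_t$ by the same power, so that $h_t$ is not a scalar but $h_t^t$ is. The condition at $t$ is vacuous unless $h_t^t=c_t^t$. Let $\pi$ be the set of remaining primes, and let $P_t=\frac1t\sum_{i=0}^{t-1}(h_t/c_t)^i$. For $\varnothing\ne S\subseteq\pi$, let $\rho_S$ be the maximum of $|\tr u|/\theta_1(1)$ over the products $u=\prod_{t\in S}h_t^{i_t}$ with $0<i_t<t$. Expanding the product gives
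\begin{equation}\label{eq:sieve}
\tr\prod_{t\in\pi}(1-P_t)\ \ge\ \theta_1(1)\prod_{t\in\pi}\Big(1-\frac1t\Big)\Big(1-\sum_S\rho_S\Big).
\end{equation}
We must show that this exceeds $1$. Orthogonality on the coset $X_1u$ gives $|\tr u|^2\le|C_{X_1}(u)|$. By the known centralizers (\cite[Chapter~4]{GLS}, \cite{LiS}), an automorphism of prime order has at most $q^a$ fixed points, and at most $\frac32q^b$ if its order is neither $2$ nor $p$. The values of $a$ and $b$ are given below, with the number $n_+$ of positive roots, $e_1=n_+-\nu-a/2$ and $e_2=n_+-\nu-b/2$.
\[
\begin{array}{c|ccccc}
l& n_+ & a & b & e_1 & e_2\\\hline
4&24&36&22&6&13\\
6&36&56&46&5&10\\
7&63&99&79&7.5&17.5\\
8&120&190&134&13&41
\end{array}
\]
We have $|X_1|_{p'}\ge0.7\,q^{n_++l}$. With $\kappa=z(1+1/q)^l/0.7$, it follows that $\rho_S\le\kappa q^{-e_1}$ for all $S$, and $\rho_S\le1.23\,\kappa q^{-e_2}$ when $S\not\subseteq\{2,p\}$.

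A prime $t\in\pi\setminus\{2,3,p\}$ either divides $\log_pq$ or corresponds to an inner automorphism. The product of the primes of the second kind divides the order of a maximal torus. So the product of all these primes is at most $q(q+1)^l$, and $2^{|\pi|}\le8\sqrt{q(q+1)^l}$. For $q\ge3$ we obtain
\[
\sum_S\rho_S\le3\kappa q^{-e_1}+8\sqrt{q(q+1)^l}\cdot1.23\,\kappa q^{-e_2}<0.30+0.45,
\]
the worst case being $l=6$, $q=3$. For $q=2$, the order of a maximal torus has at most two prime divisors $\ge5$ if $l\le7$, and at most three if $l=8$. The worst case is again $l=6$, where $\sum\rho_S<0.51+15\cdot0.02$. Since $\theta_1(1)>10\cdot2^{|\pi|}$ in all cases, the right side of \eqref{eq:sieve} exceeds $1$.

\stage{Step 2}{If $h$ implements an automorphism of $X$ in the representation $\theta$, then it has an admissible eigenvector.}

Write $h$ as a tensor product of operators of finite order, one for each cycle on the $k$ factors. Choose eigenvectors for the cycles in turn, and deal with $t$ at the last cycle whose $t$-part is not a scalar. This reduces us to a single cycle, of length $j>1$ by Step~1. Then we can write
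\[
h(v_1\otimes\dots\otimes v_j)=h'v_j\otimes v_1\otimes\dots\otimes v_{j-1}.
\]
If $v_0,v_1$ are independent eigenvectors of $h'$ with eigenvalues $a_0,a_1$, the orbit of $v_1\otimes v_0\otimes\dots\otimes v_0$ shows that every $j$th root of $a_1a_0^{j-1}$ is an eigenvalue of $h$. Fix $v_0$. If $t\nmid j$ is one of the given primes, then $h'_t$ is not a scalar, and the condition at $t$ excludes one value of $(a_1)_t$. By Step~1, some $v_1$ meets all these conditions. The conditions at the primes dividing $j$ are met by the choice of the root.

\stage{Step 3}{Conclusion.}

Apply Lemma~\ref{lem:levi} to a generic $v\in V\cap Y$, and let $g,a,c$ be as in (D3). Choose $e$ to be the order of $ca$ divided by the product of its prime divisors. Let $h$ be the operator $(cg)^e$ in $\wh\theta$, and let $t$ divide the order of $ca$. If $h_t$ is a scalar, then it equals $((ca)^e)_t\ne1$ by (D1). For the other $t$, set $c_t=1$. An admissible eigenvalue of $h$ is of the form $(ca')^e$, and $a'$ is as required in (D3). This contradicts Lemma~\ref{lem:levi}.
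\end{proof}

\subsection{The action of $\sT$}

\begin{lem}\label{lem:rational}
Outside type $A$, let $\sigma\in\sT_r$, where $r$ does not divide the order of $\lambda$. Then $\sigma$ fixes $\theta$, and $\omega_\sigma$ is trivial on $G$.
\end{lem}

\begin{proof}
We may assume that $r\ge7$. Let $\eta$ extend $\theta$ to $E=X\langle g_0\rangle$, where $g_0\in G$ is an $\ell$-element. We must show that $\sigma$ fixes $\eta$. Let $h\in E$ have $r$-part $x\in X$ and $r'$-part $y$.

Suppose that $r=p$. Then $y$ is a semisimple automorphism of $\bG$, so $\bG^y$ is connected reductive \cite[\S8]{St}. In a finite reductive group of good characteristic, the generators of a cyclic $p$-subgroup lie in at most two conjugacy classes \cite{TZ}. As $\sigma$ has odd order, $x^\sigma$ is conjugate to $x$ in $C_X(y)$. So $\sigma$ fixes $\eta(h)$.

Suppose that $r\neq p$. Then $\bL=C_\bG(x)$ is a Levi subgroup, and $x\in\rZ(\bL)^\circ$. Since $y$ has order prime to $r$, the element $x$ lies in a central torus of $\bL$ centralized by $y$. A generic cocharacter of this torus gives a $y$-stable parabolic subgroup $\bL\bU$. Form the variety $\cY$, and consider the virtual character
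\[
\eta^*(u)=\frac1{|X|}\sum_{g\in uX}\eta(g)\mathscr L(g,u)
\]
of $\bL^F\langle y\rangle$. By (L1), the central $r$-element $x$ acts trivially on each $(\eta\otimes\mathrm H^i_c(\cY))^X$. So $\eta^*(h)=\eta^*(y)$, which is fixed by $\sigma$.

If $z\in\cY$ is fixed by the $r$-part $(g_r,x)$ of $(g,h)$, then $z^{-1}g_rz=x$. Hence $z^{-1}F(z)\in\bL\cap\bU=1$, that is, $z\in X$. The fixed point formula \cite[3.2]{DL} now gives
\[
\mathscr L(g,h)=|\{z\in X\mid z^{-1}gz=h\}|.
\]
Therefore $\eta^*(h)=\eta(h)$.
\end{proof}

The next argument exploits the duality involution; compare \cite{Pr}.

\begin{lem}\label{lem:duality}
Suppose that $\wt\theta$ is determined by its multiplicities in the Deligne--Lusztig characters. Let $\sigma\in\sT$ satisfy $\wt\theta^\sigma=\wt\theta z$ for some $z\in\Lin(\wt X/X)$. Then $\sigma$ fixes $\theta$. If $z$ has order prime to $\ell$, or if the type is neither $A$ nor $E_6$, then $\omega_\sigma=1$.
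\end{lem}

\begin{proof}
Let $\iota$ be the pinned automorphism of $\wt\bG$ acting as minus the longest element of the Weyl group. It commutes with $F$, inverts $\wt X/X$, and is central in $\Aut(X)$ modulo the automorphisms induced by $\wt X$. It sends each Deligne--Lusztig character to its complex conjugate, so it does the same to $\wt\theta$.

The abelian group $\wt X/X$ is transitive on the set $\Omega$ of constituents of $\wt\theta|_X$. As $\sigma$ commutes with this action, it acts on $\Omega$ as an element of $\wt X/X$. The composite of $\iota$ with complex conjugation acts on $\Omega$, and both commutes with and inverts this permutation. Since the permutation has odd order, it is trivial.

Under either of the last hypotheses, $\omega_\sigma$ is trivial on $\wt X_\theta$. In the first case, the Clifford correspondent of $\wt\theta$ extends $\theta$ and is multiplied by $z$ under $\sigma$. In the second, the diagonal outer automorphisms form a $2$-group. Choose $a\in\iota\ad(\wt X)$ sending $\theta$ to $\bar\theta$. For $g\in\Aut(X)_\theta$, formula \eqref{eq:twist} gives $\overline{\omega_\sigma(g)}=\omega_\sigma(a^{-1}ga)$. As $a^{-1}gag^{-1}$ is induced by $\wt X_\theta$, the character $\omega_\sigma$ is real. Having odd order, it is trivial.
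\end{proof}

\subsection{The classical case}

\begin{lem}\label{lem:twoprimes}
Let $Y\otimes\Q$ be contained in a space with basis $(e_i)$, each $e_i$ being attached to a factor of $\bG$. Suppose that $W$, $B$ and $p^{-1}F$ act by signed permutations of this basis, and that the space of $B$-fixed vectors is $V$. Let $\kappa$ be a $B$- and $F$-invariant character of $\bigoplus\Z e_i$ of order prime to $2p$, such that $W_\pi$ fixes $\kappa_\pi$ for all $\pi$. Then no $\kappa(e_i)$ has order divisible by two primes $\ge7$.
\end{lem}

\begin{proof}
Suppose that $r_1,r_2\ge7$ both divide the order of $\kappa(e_i)$. For a $B$-orbit $j$ of factors and $x\ne1$, let $v_{j,x}\in V_\pi$ be the sum of the vectors $\pm e_{i'}$ attached to $j$ on which $\kappa_\pi$ takes the value $x$. The non-zero $v_{j,x}$ are independent, except that $v_{j,x^{-1}}=-v_{j,x}$. They are permuted by $p^{-1}F$. The period $d$ of $v_{j,x}$ is the least common multiple of $m_0$ and of the order of $p$ modulo the order of $x$. By Lemma~\ref{lem:smith}(i), the orbit has sum zero, so it contains $-v_{j,x}$. Thus $p^{d/2}+1$ divides $\delta_\pi$, and is a multiple of the order of $x$.

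Apply this to $x=\kappa_\pi(e_i)$ for $\pi=\{r_1\}$, $\{r_2\}$ and $\{r_1,r_2\}$. We get periods $d_1$, $d_2$ and $d=\operatorname{lcm}(d_1,d_2)$, with $d/d_1$ and $d/d_2$ odd. If $d=d_1$, then $r_2$ divides $\delta_{r_1}$, contrary to Lemma~\ref{lem:smith}(ii). Likewise $d\neq d_2$, so $d\ge30$. By Zsigmondy's theorem, there is a prime $t$ modulo which $p$ has order $d$. Then $t>30$ and $t\notin\{r_1,r_2\}$, while $t$ divides $\delta_{\{r_1,r_2\}}$. This again contradicts Lemma~\ref{lem:smith}(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lie} in types $B_l$, $C_l$ with $l\ge3$ and $D_l$ with $l\ge5$]
The characters over $\theta$ with central character of $2$-power order form one orbit under a $2$-group of linear characters. Hence $\sT_\theta=\sT_{\wt\theta}$. Let $\sigma$ belong to this group. By (L4) and Lemma~\ref{lem:duality}, it suffices to show that each $\sigma_r$ fixes $\wt\theta$.

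There is $w\in W$ with $\wt\lambda\circ w=\wt\lambda^\sigma$. Replacing $w$ by its $\ell$-part, we may assume that it is an $\ell$-element. The Deligne--Lusztig characters in the series of $\wt\theta$ are indexed by the coset $W_\lambda^\circ F$, so the multiplicities of $\wt\theta$ form a function $f$ on this coset. By (L4), the equality $\wt\theta^\sigma=\wt\theta$ is equivalent to the invariance of $f$ under conjugation by $w$.

Use the standard coordinates $e_i$, and let $\kappa$ be the odd part of $\lambda$. For $r\ge7$, let $I_r=\{i\mid\kappa_r(e_i)\ne1\}$. These sets are stable under $F$ and $w$, and are disjoint by Lemma~\ref{lem:twoprimes}. Let $w^{(r)}$ act as $w$ on the coordinates in $I_r$, and trivially on the others. It has odd order, so it lies in $W$.

We have $\wt\lambda\circ w^{(r)}=\wt\lambda^{\sigma_r}$. This is clear for the odd part of $\wt\lambda$, which is trivial on central cocharacters. The $2$-part is fixed by $w$, hence by $w^{(r)}$, because after localizing at $2$ the image of $w^{(r)}-1$ lies in that of $w-1$. Finally, $W^\circ_\lambda$ is the product of two $F$-stable reflection groups, acting on $I_r$ and on its complement. By (L4), $f$ is a corresponding product of two rational-valued functions. As $w$ has odd order and fixes $f$, it fixes both. So $w^{(r)}$ fixes $f$, and $\sigma_r$ fixes $\wt\theta$.
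\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lie} in type $A$]
Let $C\le\mu$ be the group of translations preserving $\Lambda$, and put $e=|C|$. Then $\Lambda(x)$ depends only on $y=x^e$. We regard $\Lambda$ as a function of $y$, with support $E$. Let $E_\pi$ be the set of $\pi$-parts of the elements of $E$.

Consider an element of $B$ that stabilizes the first factor. If it induces an inner automorphism of that factor, then it permutes the blocks by a translation in $C$. Every translation in $C$ occurs in this way, by the uniqueness of $(\wt\bM,\zeta)$. Otherwise it sends each $e_i$ in that factor to some $-e_{i'}$, and permutes the blocks by a map $x\mapsto z/x$ with $z\in\mu$. We then call it a \emph{flip}.

Let $\sigma\in\sT_\theta$, so that $\wt\theta_1^\sigma=\wt\theta_1z$ with $z\in\mu$. This means that $w(y)=z^{-e}\sigma(y)$ preserves $\Lambda$. No non-trivial translation of $y$ by an element of $\mu^e$ preserves $\Lambda$. Hence $w$ acts with $\ell$-power order. For the same reason, it commutes with every $\Lambda$-preserving map $y\mapsto z_1^ey^{\pm p^j}$ with $z_1\in\mu$. Let $w^{(r)}$ act as $w$ on $r$-parts and trivially on $r'$-parts. Note that $w^{(2)}=1$.

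\stage{Claim}{Each $w^{(r)}$ preserves $\Lambda$.}

The claim says that $\wt\theta_1^{\sigma_r}=\wt\theta_1z_r$, where $z_r$ is an $r$-element. It applies equally to every $\wt\theta_i$, so the proposition then follows from Lemma~\ref{lem:duality}.

We use the following observation. If a product of some of the $w^{(r)}$ preserves $\Lambda$, and each $y\in E$ is moved by at most one of them, then each of them preserves $\Lambda$. Indeed, at every point of $E$ it agrees with that product or with the identity.

\stage{Case 1}{There is a flip.}

A flip has a unique fixed point on the roots of unity of odd order. Rescale the odd part of $\wt\lambda^e$ on each factor so that this point becomes $1$. By uniqueness, the resulting character $\kappa$ is invariant under $B$ and $F$. The flips also force every $B$-fixed vector to have coordinate sum zero on each factor, so Lemma~\ref{lem:twoprimes} applies. As $w$ commutes with the flip, it acts as $\sigma$ on the rescaled odd parts. So each $y\in E$ is moved by at most one $w^{(r)}$, and the claim follows.

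\stage{Case 2}{There is no flip.}

Choose $b\in B$ such that $bF^{m_0}$ stabilizes the first factor. It acts there as $Q=\pm p^{m_0}$ times a permutation, whose inverse induces a $\Lambda$-preserving map $f(y)=z_1^ey^Q$. The space $V^0_\pi$ is the permutation module on $E_\pi$ with one trivial summand removed. Thus
\[
\delta_\pi=\Big|\frac1{Q-1}\prod_O(Q^{|O|}-1)\Big|,
\]
where $O$ runs over the $f$-orbits in $E_\pi$.

Let $t$ be an odd prime dividing $Q-1$. Since $t\nmid\delta_{t'}$ by Lemma~\ref{lem:smith}, the set $E_{t'}$ is a single orbit, of length prime to $t$. On $E_t$, the map $f$ has $t$-power order. So some power of $f$ is trivial on $E_t$ and transitive on $E_{t'}$. It follows that $E=E_t\times E_{t'}$, and that on $E$ the function $\Lambda$ depends only on the first coordinate. Hence $w^{(t)}$ preserves $\Lambda$.

The product of the remaining $w^{(r)}$ therefore preserves $\Lambda$. For $r\nmid Q-1$, the map $f$ has a unique fixed point on $r$-parts. After rescaling this point to $1$, the maps $f$ and $w$ act on $r$-parts as the $Q$th power and as $\sigma_r$. By the observation, it remains to exclude that some $y\in E$ has non-trivial components at two such primes $r_1,r_2\ge7$.

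Let $d_1,d_2$ be the periods of these components under $f$, and let $d=\operatorname{lcm}(d_1,d_2)$. If $d=d_1$, then $r_2\mid\delta_{r_1}$, contrary to Lemma~\ref{lem:smith}. Likewise $d\ne d_2$, so $d\ge6$. Also $(Q,d)\neq(2,6)$, since $r_i\ge7$. Zsigmondy's theorem gives a prime $t$ modulo which $Q$ has order $d$. It is odd, differs from $r_1$ and $r_2$, and divides $\delta_{\{r_1,r_2\}}$. This contradicts Lemma~\ref{lem:smith}.
\end{proof}

\subsection{The exceptional case}

\begin{proof}[Proof of Proposition~\ref{prop:lie} in types $B_2$, $D_4$, $G_2$, $F_4$, $E_6$, $E_7$, $E_8$]
Let $\sigma\in\sT_\theta$. We must show that each $\sigma_r$ fixes $\theta$, and that $\omega_{\sigma_r}$ is trivial on $G$. By Lemma~\ref{lem:rational}, we may assume that $S=\{r\mid\sigma_r\ne1\}$ is a non-empty set of prime divisors of the order of $\lambda$. Then $V\neq0$ by Lemma~\ref{lem:lattice}. Choose an $\ell$-element $w\in W$ with $\lambda\circ w=\lambda^\sigma$. It normalizes $B$ and each $W_r$, and commutes with $F$ modulo $B$. So it acts on $V^0$ and on each $V_r^0$, commuting with $F^{m_0}$. Let $\Psi$ be the part of $\Phi_\lambda$ in the first factor.

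\stage{Step 1}{We have $\dim(w-1)V^0\ge2|S|$. In particular, $\Psi$ has rank at most $l-2|S|$.}

Let $r\in S$. The character $\lambda_r$ is $F$-invariant and non-trivial on $(w-1)Y$. By Lemma~\ref{lem:lattice}, $r$ divides the determinant of $F-1$ on $(w-1)V_r$. So $(w-1)V_r^0$ has a composition factor $U_r$ for $\langle w,F^{m_0}\rangle$ such that $r$ divides $\det(F^{m_0}-1\mid U_r)$. By Lemma~\ref{lem:smith}, no other member of $S$ divides this determinant. Thus the $U_r$ are pairwise non-isomorphic. Each has even dimension, since $w$ has neither $1$ nor $-1$ as an eigenvalue on it. Finally, $V^0$ is orthogonal to $\Psi$.

In type ${}^2F_4$, no $U_r$ is a plane. Otherwise $F^{m_0}$ would act on it as an element of $\Q(\sqrt{-3})$ of norm $2^{m_0}$, whereas $m_0$ is odd. So in this type $|S|=1$ and $\Psi=\varnothing$.

\stage{Step 2}{We have $|S|=1$.}

In types $B_2$, $G_2$ and $D_4$, the space $(w-1)Y_1\otimes\Q$ has dimension at most $2$, so this follows from Step~1. In the other types, the degree formula of Jordan decomposition shows that
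\begin{equation}\label{eq:degree}
\wt\theta_1(1)\ge\frac{|X_1|_{p'}}{q^{|\Psi|/2}(q+1)^l}.
\end{equation}
If $|S|\ge2$, then $\Psi$ has rank at most $l-4$, so $|\Psi|/2\le\nu$. The ratio $\wt\theta_1(1)/\theta_1(1)$ is at most $|\rZ(X_1)|$. So \eqref{eq:degree} contradicts Lemma~\ref{lem:size}, except possibly for ${}^2E_6(2)$. In that group, a plane $U_r$ has $|\det(F-1\mid U_r)|\le9$, which forces $r=7$. Hence $\dim V^0=6$ and $\Psi=\varnothing$. Since $3<2^\nu$, the contradiction persists.

Thus $\sigma=\sigma_r$ for a single $r$. It remains to check the hypotheses of Lemma~\ref{lem:duality}.

\stage{Step 3}{The character $\wt\theta$ is determined by its multiplicities.}

By Step~1 and (L4), the only other possibility is that $X_1=E_8(q)$, that $\Psi$ has type $E_6$, and that $\upsilon$ is given on each copy by a member of the cuspidal pair in (L4). Write $\phi_i$ for the value at $q$ of the $i$th cyclotomic polynomial. By \cite[\S13.9]{Ca}, the degree of such a character is $q^7/(3P)$ times the $p'$-part of the order of the group of type $E_6$. Here $P$ is $\phi_3^3\phi_6^2\phi_9\phi_{12}$ or $\phi_6^3\phi_3^2\phi_{18}\phi_{12}$, so $P\le16q^{20}$. Hence
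\[
\theta_1(1)\ge\frac{|X_1|_{p'}}{48\,q^{13}(q+1)^2}\ge\frac{|X_1|_{p'}}{q^{12}(q+1)^8},
\]
contrary to Lemma~\ref{lem:size}. This completes the proof outside type $E_6$.

\stage{Step 4}{In type $E_6$, we have $\omega_\sigma=1$.}

By the last paragraph of the proof of Lemma~\ref{lem:duality}, it suffices to show that $\omega_\sigma$ is trivial on $\wt X_\theta$. Suppose that this fails, say on the first copy. Then $\ell=3$, the character $\wt\theta_1$ extends $\theta_1$, and $\wt\theta_1^\sigma=\wt\theta_1z$ with $z_3\ne1$. We now work in the first factor. There is $u\in W$ with $\wt\lambda^\sigma=z\cdot(\wt\lambda\circ u)$. It normalizes $\Psi$ and fixes $\lambda_{r'}$. It does not fix $\wt\lambda_3$, so $u\notin W_{r'}$.

By the description of disconnected centralizers in the adjoint group \cite{Bo}, the system $\Phi_{r'}$ is then spanned by a proper subset of the extended Dynkin diagram that is stable under the rotation of order $3$. Moreover $u$ induces this rotation or its inverse, modulo $W_{r'}$. So $\Phi_{r'}$ is empty or of type $A_1$, $3A_1$, $4A_1$, $3A_2$ or $D_4$.

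If $\Psi=\Phi_{r'}$, then $V_{r'}=V\supseteq V_r$. So $r\mid\delta_{r'}$ by Step~1, contrary to Lemma~\ref{lem:smith}. Hence $\Psi$ is a proper $u$-stable Levi subsystem of $\Phi_{r'}$. Since $u$ permutes the components of $3A_2$ and acts as triality on $D_4$, such a subsystem has at most $3$ positive roots. As $\theta_1(1)=\wt\theta_1(1)$, inequality \eqref{eq:degree} contradicts Lemma~\ref{lem:size}.
\end{proof}

\section{Eigenvalues whose order is the conductor}\label{sec:proof}

\subsection{Towards the proof of Theorem~\ref{thm:main}}
We first dispose of the remaining quasisimple groups.

\begin{lem}\label{lem:other}
Let $X_1$ be the universal cover of a non-abelian simple group $S$. Let $X=X_1^k\trianglelefteq G$, with $G$ transitive on the factors, and let $\theta=\theta_1\otimes\dots\otimes\theta_k\in\Irr(X)$ be $G$-invariant. Suppose that $S$ is alternating, sporadic or the Tits group, or that $S$ is of Lie type and $\theta_1$ is non-trivial on the exceptional part of the Schur multiplier. Then $\theta$ is $\ell$-rigid in $G$.
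\end{lem}

\begin{proof}
The $\theta_i$ are conjugate, so $\sT_\theta=\sT_{\theta_1}$. If $X_1$ is the double cover of an alternating group, then every square in the Galois group fixes all its conjugacy classes, so $\sT$ fixes $\theta_1$.

The other groups are finite in number and appear in \cite{At}. Suppose that $\sigma\in\sT_{r_1}$ and $\tau\in\sT_{r_2}$ both move $\theta_1$, where $r_1\neq r_2$. Then $\theta_1+\theta_1^{\sigma\tau}\ne\theta_1^\sigma+\theta_1^\tau$. As in \cite{Br}, an element on which the two sides differ has order divisible by $r_1r_2$. So $S$ has an element of order $r_1r_2$. But $r_1\equiv r_2\equiv1\pmod\ell$ forces $r_1r_2=91$ or $r_1r_2>119$, and no such element order occurs in these groups. Thus at most one $\sT_r$ moves $\theta_1$, and $\theta$ is $\ell$-split.

The stabilizer of $\theta_1$ in $\operatorname{Out}(S)$ is a $2$-group. Indeed, $\operatorname{Out}(S)$ is itself a $2$-group unless $S$ is $\mathrm{PSL}_3(4)$, $\mathrm{PSU}_6(2)$, $\Omega_8^+(2)$, ${}^2B_2(8)$ or ${}^2E_6(2)$. In these cases its odd part has order $3$, and acts without fixed points on the exceptional multiplier \cite[\S6.3]{GLS}.

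Now let $a$ be an $\ell$-element of $\Aut(X)_\theta$. On a cycle of factors of length $j$, the automorphism $a^j$ is inner. Hence in \eqref{eq:twist} we can choose $A$ and $x$ so that $\rho(x)A$ merely permutes suitably identified tensor factors. Its trace is a positive integer, so $\omega_\sigma(a)=1$.
\end{proof}

Here is the alternative announced in the introduction.

\begin{thm}\label{thm:tech}
Every irreducible character of a finite group has a descent, or is $\ell$-split for every odd prime $\ell$.
\end{thm}

\begin{proof}
Let $\chi\in\Irr(G)$ have no descent, and fix $\ell$. We use induction on $|G:\rZ(\chi)|$. By Lemma~\ref{lem:descent}, the character $\chi$ is primitive, and we may assume that it is faithful and non-linear. Let $\lambda$ be its central character on $Z=\rZ(G)$, and let $N/Z$ be a minimal normal subgroup of $G/Z$. The restriction of $\chi$ to $N$ is a multiple of a faithful character $\theta\in\Irr(N)$.

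\stage{Step 1}{The character $\theta$ is $\ell$-rigid in $G$.}

Suppose that $N/Z$ is abelian. By primitivity $\rZ(N)=Z$. So $\theta$ vanishes off $Z$, and $|N|$ and $|Z|$ have the same prime divisors. Thus $\sT_\theta=\sT_\lambda=\prod_{r\nmid|N|}\sT_r$, and $\theta$ is $\ell$-split. This group fixes every character of $N\langle g\rangle$ when $g$ is an $\ell$-element. So $\theta$ is $\ell$-rigid.

Otherwise $N=KZ$, where $K=[N,N]$ is a central product of $k$ conjugate quasisimple groups. If these are quotients of a group $X_1$ as in Proposition~\ref{prop:lie}, take that group. If not, let $X_1$ be their universal cover. The action of $G$ lifts to $X=X_1^k$, and the covering map $X\to K$ gives a surjection $X\rtimes G\to G$. The inflation of $\chi$ has no descent. By the classification of finite simple groups, Proposition~\ref{prop:lie} or Lemma~\ref{lem:other} applies. So the inflation $\theta'$ of $\theta|_K$ to $X$ is $\ell$-rigid in $X\rtimes G$. Now $\sT_\theta=\sT_{\theta'}\cap\sT_\lambda$, so $\theta$ is $\ell$-split. By \eqref{eq:twist}, the characters $\theta$ and $\theta'$ have the same $\omega_\sigma$ on $G$.

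\stage{Step 2}{The character $\chi$ is $\ell$-split.}

By Step~1 and Lemma~\ref{lem:twist}, after inflating to a central extension $\wh G$ we have $\chi=\wh\theta\beta$. Here $\wh\theta$ is a $\sT_\theta$-invariant extension of $\theta$, and $\beta\in\Irr(\wh G)$ is trivial on $N$. By Gallagher's theorem, $\sT_\chi=\sT_\theta\cap\sT_\beta$. By Lemma~\ref{lem:descent}, the character $\beta$ has no descent. Since $|\wh G:\rZ(\beta)|\le|G:N|<|G:Z|$, it is $\ell$-split by induction. As $\theta$ is $\ell$-split too, so is $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $|G|$. If $\chi$ has no descent, apply Theorem~\ref{thm:tech} and Corollary~\ref{cor:split}. Otherwise let $(H,\psi)$ be a descent. Condition (D2) with $\mu=1$ gives $\Q(\chi)\subseteq\Q(\psi)$, so $c(\chi)$ divides $c(\psi)$. By induction, some $g\in H$ has an eigenvalue of order $c(\psi)$ in $\psi$. By (D3), it has an eigenvalue in $\chi$ whose order is a multiple of $c(\chi)$. A suitable power of $g$ then has an eigenvalue of order exactly $c(\chi)$.
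\end{proof}

\subsection{Examples}

\begin{exe}\label{exe:A8}
In the $7$-dimensional irreducible representation of the alternating group $A_8$, the order of every eigenvalue divides the length of a cycle. The representation is faithful and $A_8$ has elements of order $15$, but no eigenvalue has order $15$.
\end{exe}

\begin{exe}
The hypothesis of Proposition~\ref{prop:witness} can fail. The group $\Gamma=C_6\times C_6$ has seven subgroups of prime order. Let $n$ be a product of seven distinct primes congruent to $1$ modulo $6$. Map $(\Z/n\Z)^\times$ onto $\Gamma$ by sending its seven cyclic factors onto these subgroups, and let $\Delta$ be the kernel. A faithful character of $C_n$ induces an irreducible character of $C_n\rtimes\Delta$ with conductor $n$ and Galois group $\Gamma$. Every linear character of $\Gamma$ is trivial on a witness of order $2$ and on a witness of order $3$.

No such example has fewer than seven primes. Indeed, an abelian group has a character that is non-trivial on any $t$ given subgroups of prime order $t$, and $(2+1)+(3+1)=7$. So when $c(\chi)$ has at most six prime divisors, Proposition~\ref{prop:witness} alone proves Theorem~\ref{thm:main}, without the classification.
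\end{exe}

\begin{exe}
Deligne--Lusztig induction does not always carry eigenvalues along. The standard character of degree $4$ of $S_5\cong\PGL_2(5)$ is $-R_\bT^\bG(\lambda)$, where $\bT^F=\langle(123)(45)\rangle$ and $\lambda$ has order $6$. The eigenvalues of $(123)(45)$ in this character have orders $1$, $2$ and $3$. Thus (D1) and (D2) hold for the pair $(\bT^F,\lambda)$, while (D3) fails.
\end{exe}

\end{document}
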